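# Weighted matching with real weights in $\tilde O(mn^{7/8})$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 1990 the best strongly polynomial bound for weighted matching in general graphs has been Gabow's $O(n(m+n\log n))$. We give a Las Vegas algorithm with expected time $\tilde O(mn^{7/8})$ for arbitrary real weights. This is a polynomial improvement at every edge density. On bipartite graphs the expected time is $\tilde O(mn^{4/5})$.

## 1. Introduction

Graphs have $n$ vertices and $m\ge n/2$ edges, and $\tilde O$ hides factors polylogarithmic in $n$.

### Previous results

Edmonds [Edm65] solved weighted matching in polynomial time, and Galil, Micali and Gabow [GMG86] obtained $O(mn\log n)$. Gabow [Gab18], in work first presented in 1990, obtained $O(n(m+n\log n))$. This matches the bound of Fredman and Tarjan [FT87] for bipartite graphs, and recent accounts [MIG26, AA26] still list it as the best bound for general weights. To my knowledge, no polynomial improvement was known for real weights, even for bipartite graphs.

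Faster algorithms are known in special cases.

- Integer weights of magnitude at most $W$ take $O(m\sqrt n\log(nW))$ time [DPS18], improving [GT91]. In bipartite graphs, polynomially bounded integer weights take $m^{1+o(1)}$ time [CKL+22, BCK+23].
- Unweighted matching takes $m^{1+o(1)}$ time [OAI26]; see also [LLZ26].
- Directed shortest paths with real, possibly negative, lengths were brought below $mn$ by Fineman [Fin24] and now take $m^{1+o(1)}$ time [HLLZ26].

### New results

**Theorem 1.** Let $G$ be a graph with a perfect matching and arbitrary real edge costs. A Las Vegas algorithm finds a minimum-cost perfect matching, together with an optimal dual solution, in expected time
$$\tilde O(mn^{7/8}).$$
If $G$ is bipartite, the expected time is $\tilde O(mn^{4/5})$.

As in Edmonds' algorithm, real numbers are only added, subtracted, compared and halved. All other work uses $O(\log n)$-bit words. Running Gabow's algorithm in parallel makes the number of steps polynomial in the worst case. For rational inputs all numbers then have polynomial length, so the algorithm is strongly polynomial. Unlike Gabow's algorithm, ours is randomized, and we do not claim linear space.

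**Corollary 2.** The same bounds hold for maximum-weight matching. A shortest $s$–$t$ path in an undirected graph with real lengths and no negative cycle can be found in expected time $\tilde O(mn^{7/8})$.

*Proof.* Both reductions are standard. For the first, negate the weights and join two copies of $G$ by zero-cost edges between twins.

For the second (see [CGS15]), replace each vertex other than $s,t$ by two copies joined by a zero-cost edge. A nonnegative edge $uv$ joins every copy of $u$ to every copy of $v$. A negative edge $e=uv$ becomes a zero-cost edge $e_ue_v$, with $e_u$ joined to the copies of $u$ at cost $c(e)$, and $e_v$ joined to the copies of $v$ at cost $0$. The negative edges form a forest, so there are $O(n)$ vertices and $O(m)$ edges. A perfect matching corresponds to an $s$–$t$ path plus disjoint cycles of nonnegative cost. ∎

### Approach

The algorithm works in phases. A phase solves the instance approximately. It then deletes edges with large slack and splits the instance along blossoms with large dual value, in the spirit of Tardos [Tar85]. Two ingredients make this fast.

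1. We *predict* the dual value of each vertex as a median over short walks. A wrong prediction destroys a constant fraction of these walks, so there are few mistakes in total. This is the halving argument of online learning [Lit88].
2. We give a *warm start* whose time depends on the total degree of the mispredicted vertices, however large the errors are. Dinitz et al. [DIL+21] analysed warm starts in terms of $\ell_1$ error. Our searches stop at random vertices, as in the local cut algorithms of [FNS+20].

## 2. Certificates and known tools

Graphs have no loops but may have parallel edges. In Sections 2–5, $n\ge2$ and $m$ are upper bounds on the numbers of vertices and edges, with $n/2\le m\le n^2$. We write $\|\cdot\|$ for the maximum norm.

An *instance* is a pair $(G,c)$ in which $G$ has a perfect matching. We write $\operatorname{opt}(G,c)$ for the minimum cost of a perfect matching, or $+\infty$ if there is none. For $y:V\to\mathbb R$, the cost function $c-y$ is $uv\mapsto c(uv)-y(u)-y(v)$. A graph is *factor-critical* if deleting any one vertex leaves a graph with a perfect matching. A single vertex is factor-critical.

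A **dual** for $(G,c)$ consists of a function $Y:V\to\mathbb R$, a laminar family of vertex sets called *blossoms*, and a value $z_B\ge0$ for each blossom $B$. The *children* of $B$ are the maximal blossoms or singletons properly contained in $B$. Each blossom has an odd number, at least three, of children, and comes with a cycle through its contracted children. Put
$$Z(u,v)=\sum_{B\ni u,v}z_B,\qquad \sigma(uv)=c(uv)-Y(u)-Y(v)+2Z(u,v).$$
We require every *slack* $\sigma(e)$ to be nonnegative, and every cycle edge to be *tight*, meaning $\sigma(e)=0$.

A *node* is a maximal blossom or a vertex in no blossom. A dual is **complete** if $V$ is a blossom and $z_V=0$.

A **certificate** is a dual together with a matching $M$ of tight edges that has $(|B|-1)/2$ cycle edges inside each blossom $B$. It is *perfect* if $M$ is perfect. As usual, a blossom can be rematched in linear time to expose any one of its vertices. In particular, it induces a factor-critical graph.

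Given a certificate, every matching $N$ satisfies
$$c(N)-c(M)=\sigma(N)+Y(V(N))-Y(V(M))+2\sum_B z_B\,d_B(N),\tag{1}$$
where $d_B(N)=(|B|-1)/2-|N\cap E(G[B])|$ is a nonnegative integer. Hence the matching of a perfect certificate is optimal. To **solve** an instance means to find a perfect certificate. Adding $y$ to $Y$ turns a certificate for $c-y$ into one for $c$.

**Edmonds' search** [Edm65, GMG86, Gab18]. A search from a free vertex grows an alternating tree of nodes by grow, blossom and expand steps, and maintains a certificate. A dual adjustment raises $Y$ and $z$ on outer nodes and lowers them on inner nodes, all by the same amount. The search augments when a tight edge joins an outer vertex to another free node. It takes $\tilde O(m)$ time.

If a dual adjustment is unbounded, then the inner nodes form a set $I$ of single vertices, and the outer nodes are $|I|+1$ odd components of $G-I$. This is impossible if $G$ has a perfect matching. If $G$ is factor-critical, it forces $I=\emptyset$ and makes $V$ the only outer node. A new free vertex can always be added to a certificate by giving it a low enough $Y$-value. We obtain:

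- **(S1)** In an instance, a certificate with $f$ free vertices is made perfect by $f/2$ searches.
- **(S2)** If $G$ is factor-critical with at least three vertices, one search turns a perfect certificate for $G-b$ into a complete dual for $G$. We stop the search when $V$ becomes a blossom.

**Cardinality and integer matching.** Put $\Gamma=\sqrt n$ for general graphs and $\Gamma=n^{1/5}$ for bipartite graphs.

- **(C)** A maximum-cardinality matching can be found in $\tilde O(m\Gamma)$ time.
- **(I)** Given an instance with integer costs $c$ of magnitude $n^{O(1)}$, we can find in $\tilde O(m\Gamma)$ time a perfect certificate for some $c'$ with $\|c'-c\|\le2$. Its values are dyadic rationals with $O(\log n)$ bits.

For general graphs, (C) is [MV80]. Statement (I) is the scaling algorithm of Gabow and Tarjan [GT91]; see also [Gab20, §2]. That algorithm returns a perfect matching, blossoms and dual values that violate feasibility and tightness by at most $2$ per edge. We absorb the violations into $c'$.

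For bipartite graphs, both tasks take expected time $m^{1+o(1)}$. Use minimum-cost flow [CKL+22, BCK+23], and obtain the duals from one shortest-path computation [BNW22].

## 3. Splitting an instance

Complete duals are canonical [GT91, CGS15]. We need a quantitative form of this fact.

**Lemma 3.** Let a graph with at most $h$ vertices have complete duals $(Y,Z)$ for $c$ and $(Y',Z')$ for $c'$, where $\|c-c'\|\le\varepsilon$. Then for all $u,v$, including $u=v$,
$$|Y(v)-Y'(v)|\le h\varepsilon,\qquad |Z(u,v)-Z'(u,v)|\le h\varepsilon .$$

*Proof.* Rematch the blossom $V$ to expose $v$. By (1), the resulting matching is optimal in $G-v$, and $\operatorname{opt}(G-v,c)+Y(v)$ does not depend on $v$. The same holds for $c'$. So there is a constant $\gamma$ with $|Y(v)-Y'(v)-\gamma|\le(h-1)\varepsilon/2$ for all $v$.

Put $g=c-Y$ and $g'=c'-Y'$. Then $|g(e)-g'(e)+2\gamma|\le h\varepsilon$ on every edge. We claim that for $u\ne v$,
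$$-2Z(u,v)=\min_{u\text{–}v\text{ paths }P}\ \max_{e\in P}g(e).$$
Let $B$ be the smallest blossom containing $u$ and $v$. The cycle edges inside $B$ connect $B$, and each has $g\le-2Z(u,v)$. Conversely, every $u$–$v$ path leaves the child of $B$ containing $u$, by some edge $ab$. Every blossom containing $a$ and $b$ contains $B$, so $g(ab)\ge-2Z(a,b)\ge-2Z(u,v)$. This proves the claim.

It follows that $|Z(u,v)-Z'(u,v)-\gamma|\le h\varepsilon/2$ for $u\ne v$. Both $Z$ and $Z'$ have minimum $0$ over such pairs, so $|\gamma|\le h\varepsilon/2$. This gives both bounds. The case $u=v$ follows from $Z(v,v)=\max_{u\ne v}Z(u,v)$. ∎

Call $G'$ a **reduction** of $G$ if:

- its vertices are disjoint subsets of $V(G)$, each inducing a factor-critical subgraph of $G$; and
- its edges are some of the edges of $G$ that join different subsets.

We identify $\{v\}$ with $v$. A reduction of a bipartite graph is simply a subgraph.

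**Lemma 4 (splitting).** Let $(G,c)$ be an instance and $\varepsilon>0$. Suppose we have a perfect certificate for $(G,c')$, where $\|c-c'\|\le\varepsilon$. Put $h=n+1$ and $\tau=7h^3\varepsilon$.

In $\tilde O(m)$ time, without reading $c$, we can construct edge-disjoint reductions $G_1,\dots,G_p$ of $G$. Each has a perfect matching, $\sum_i|V(G_i)|=|V(G)|$, and the following hold.

**(a)** $(G,c)$ can be solved with $\tilde O(m)$ additional work by solving instances $(G_1,c_1),\dots,(G_p,c_p)$ in this order. For an edge $e$ of $G_i$, the cost $c_i(e)$ is $c(e)$ plus an offset computed in earlier steps, and $c(e)$ is not read before step $i$. We also obtain a function $y_i$ with $\|c_i-y_i\|\le\tau$.

**(b)** For each $i$ there is $x:V(G)\to\mathbb R$ such that, whenever $u,v\in V(G)$ lie in different vertices of $G_i$,
$$c(e)\ge x(u)+x(v)-\tau\quad\text{for every edge }e=uv\text{ of }G,\tag{2}$$
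$$c(e)\le x(u)+x(v)+\tau\quad\text{for every such edge that belongs to }G_i,\tag{3}$$
$$\operatorname{opt}(G-u-v,c)\ge\operatorname{opt}(G,c)-x(u)-x(v)-\tau.\tag{4}$$

*Proof.* **Construction.** Add a vertex $\rho$, joined to every vertex by an edge of cost $0$ under both $c$ and $c'$. The new graph $G^+$, with vertex set $V^+$, is factor-critical. By (S2) we obtain a complete dual $(Y',z',Z',\sigma')$ for $(G^+,c')$.

Put $\Theta=6h^2\varepsilon$. Let $K$ be the subgraph of edges with $\sigma'\le\Theta$. Call a blossom $B$ *heavy* if $B=V^+$ or $z'_B>\Theta$. The *blocks* of a heavy blossom $B$ are the maximal heavy blossoms or singletons properly contained in $B$. Let $K_B$ be $K[B]$ with its blocks contracted.

For heavy $B$, put $Y'_B=Y'-\sum_{C\supseteq B}z'_C$. Together with the blossoms inside $B$, this is a complete dual for $(K[B],c')$. For a singleton $A$, put $Y'_A=0$. For an edge $uv$ joining blocks $A_1\ni u$ and $A_2\ni v$, define
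$$c'_B(uv)=c'(uv)-Y'_{A_1}(u)-Y'_{A_2}(v).$$
Then $(K_B,c'_B)$ has a complete dual $(\hat Y',\hat Z')$ with slacks $\sigma'$. It is given by $\hat Y'(A)=Y'_B(v)-Y'_A(v)$, for any $v\in A$, and by the blossoms inside $B$ that lie in no block. For a heavy block $A$,
$$z'_A=\hat Y'(A)-\hat Z'(A,A).\tag{5}$$

In particular, $K_B$ is factor-critical. Delete one vertex from it, choosing the block that contains $\rho$ if there is one. The resulting graphs, listed bottom-up, are the $G_i$. They are edge-disjoint reductions of $G$ and have perfect matchings. The heavy blossoms are the internal nodes of a tree with $|V^+|$ leaves, so $\sum_i|V(G_i)|=|V^+|-1$.

**Proof of (b).** Let $G_i$ come from $B$, and take $x=Y'_B$. Suppose $u,v$ lie in different blocks of $B$. At most $h/2$ blossoms properly inside $B$ contain both, and none of them is heavy. So every edge $uv$ satisfies
$$\sigma'(uv)-h\Theta\le c'(uv)-x(u)-x(v)\le\sigma'(uv).\tag{6}$$
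This gives (2) and (3).

For (4), rematch $V^+$ to expose $\rho$, obtaining a perfect matching $M$ of $G$. A perfect matching $N$ of $G-u-v$ has $d_C(N)\ge1$ for every blossom $C\supseteq B$. So (1) gives $c'(N)-c'(M)\ge-x(u)-x(v)$. Passing from $c'$ to $c$ loses at most $h\varepsilon\le\tau$.

**Proof of (a).** Working bottom-up, we construct a complete dual $Y_B$ for $(K[B],c)$, for each heavy $B$. For a singleton $A$, put $Y_A=0$.

Suppose the blocks of $B$ are done. Define
$$c_B(uv)=c(uv)-Y_{A_1}(u)-Y_{A_2}(v).$$
Lemma 3, applied to $K[A]$, gives $\|Y_A-Y'_A\|\le h\varepsilon$ on each block $A$. Hence $\|c_B-c'_B\|\le3h\varepsilon$.

Let $c_i$ and $y_i$ be the restrictions of $c_B$ and $\hat Y'$ to $G_i$. The middle expression of (6) equals $(c'_B-\hat Y')(uv)$. Therefore $\|c_i-y_i\|\le h\Theta+3h\varepsilon\le\tau$.

Solve $(G_i,c_i)$, and use (S2) to obtain a complete dual $(\hat Y,\hat Z)$ for $(K_B,c_B)$. Combine its blossoms with those already constructed in the blocks, and set
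$$Y_B(v)=\hat Y(A)+Y_A(v)\quad(v\in A),\qquad z_A=\hat Y(A)-\hat Z(A,A)\quad(A\text{ a heavy block}).$$
Every edge keeps the slack it had in its block or in $K_B$. By (5) and Lemma 3 applied to $K_B$,
$$z_A\ge z'_A-2h\cdot3h\varepsilon>0 .$$
So we have a complete dual for $(K[B],c)$, which completes the induction. Errors do not accumulate across levels, because Lemma 3 is applied afresh to each $K[A]$.

At the top we have a complete dual for $(K,c)$. By Lemma 3, the slack of any edge of $G^+$ under this dual differs from $\sigma'$ by at most $(4h+1)\varepsilon\le\Theta$. So the dual is also feasible on the edges outside $K$.

Finally, rematch $V^+$ to expose $\rho$. For each blossom $C\ni\rho$, subtract $z_C$ from $Y$ on $C$ and discard $C$. The only slacks that change are those of edges leaving $C$, and they increase. No matched edge, and no cycle edge of a remaining blossom, leaves $C$. Deleting $\rho$ gives a perfect certificate for $(G,c)$.

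The searches in the edge-disjoint graphs $K_B$ take $\tilde O(m)$ time in total. We store the values $Y_B(v)$ in a union–find structure with additive offsets, so the remaining work is also $\tilde O(m)$. ∎

**Lemma 5 (refinement).** Given $\varepsilon>0$ and a perfect certificate for a cost function within $\varepsilon$ of $c$, we can find one for a cost function within $\varepsilon/2$ of $c$ in $\tilde O(m\Gamma)$ time.

*Proof.* Run Lemma 4(a) with $2\varepsilon$ in place of $\varepsilon$. At step $i$, round $c_i-y_i$ to integer multiples of $\varepsilon/8$. The integers have magnitude $O(n^3)$, so binary search finds them. Apply (I), scale back, and add $y_i$. This solves $G_i$ exactly, for costs that differ from $c_i$ by at most $3\varepsilon/8$.

Make the same changes to $c$ on the edges of $G_i$, and continue. These costs were not read in earlier steps, and the modified $c$ stays within $2\varepsilon$ of the cost function of the given certificate. So the run is a valid run of Lemma 4(a) for the final modified costs. ∎

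## 4. Warm start

Let $(G,c)$ be an instance, and let $k\ge1$ be an integer. In the application, $c$ is the cost after subtracting a prediction.

A number $\delta\ge0$ is **admissible** if both of the following hold:

1. the edges with $c<-\delta$ contain no matching with more than $k$ edges;
2. the edges with $c\le\delta$ contain a matching that misses at most $2k$ vertices.

A set $T\subseteq V$ is **$\delta$-calm** if, for all distinct $u,v\in T$, every edge $uv$ has cost at least $-\delta$ and
$$\operatorname{opt}(G-u-v,c)\ge\operatorname{opt}(G,c)-\delta .$$
Let $q(c,\delta)$ be the minimum of $\sum_{v\notin T}\deg(v)$ over all $\delta$-calm sets $T$. The empty set is calm, so $q(c,\delta)\le2m$.

**Lemma 6.** Let $\delta$ be admissible and put $q=q(c,\delta)$. In expected time
$$\tilde O\big(m\Gamma+k(k+q)\big)$$
we can find a perfect certificate for a cost function within $n^{O(\log n)}\delta$ of $c$. The error bound always holds, and the algorithm does not need to know $q$.

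*Proof.* Fix a calm set $T$ attaining $q$, and an optimal perfect matching $M^*$ for $c$. They are used only in the analysis.

**Initialization.** Obtain $c_0$ from $c$ by replacing every cost in $[-\delta,\delta]$ by $0$. Let $H$ be the set of edges with $c<-\delta$. Each has an end outside $T$, so $|H|\le q$.

Let $X$ be the set of ends of a maximal matching in $H$, so that $|X|\le2k$. Put $Y=-\|c\|$ on $X$ and $Y=0$ elsewhere, with no blossoms. Find a matching as in condition 2, and drop its edges that meet $X$. This is a certificate for $c_0$ with at most $6k$ free vertices.

Every vertex is initially *closed*. *Opening* a vertex adds all its edges to $H$, and the vertex stays open from then on. We maintain this invariant:

> $(\ast)$ Every closed vertex has $Y\le0$. Every edge outside $H$ has two closed ends and nonnegative current cost.

By $(\ast)$, edges outside $H$ automatically have nonnegative slack.

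**Rounds.** For $i=0,1,\dots,\lceil\log_2m\rceil$, put $\varepsilon_i=(4n^2)^i\delta$ and $\theta_i=n\varepsilon_i$. Round $i$ starts with a certificate for a cost function $c_i$ with $\|c_i-c\|\le\varepsilon_i$. Let $f_i$ be its number of free vertices. The round has four steps.

1. *Mark.* Mark each vertex $v$ independently with probability $p_v=\min(1,2^{-i}\deg v)$. Let $R_i$ be the marked set. No vertex is *parked* at the start of the round.

2. *Search.* While there is an unparked free vertex, run a search from it that scans only edges of $H$. Limit dual adjustments so that closed vertices keep $Y\le0$. Whenever a closed outer vertex $v$ has $Y(v)=0$, examine its mark.
   - If $v$ is unmarked, open it and continue.
   - If $v$ is marked, flip the even alternating path from the root to $v$, so that $v$ becomes free. Declare $v$ parked and end the search.

   A search may also end with an ordinary augmentation to another free node, parked or not.

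3. *Round.* Replace by $0$ each of the numbers $Y(v)$, $z_B$ and $\sigma(e)$ whose absolute value is at most $\theta_i$. Using the new numbers, define
$$c_{i+1}(uv)=\sigma(uv)+Y(u)+Y(v)-2Z(u,v).$$

4. *Rematch.* Repeatedly discard maximal blossoms with $z=0$. Contract the nodes and find a maximum-cardinality matching of the tight edges. Extend it inside the blossoms by rematching.

After the last round, finish with (S1).

**Validity.** A dual adjustment in step 2 is bounded if some outer vertex is closed. Otherwise all edges at outer vertices lie in $H$, and it is bounded because $G$ has a perfect matching. So every search ends.

Each search reduces the number of unparked free vertices, and it does not change $Y$ on other free nodes. Thus step 2 runs at most $f_i$ searches. Afterwards every free vertex is marked and has $Y=0$. No step increases the number of free vertices, so $f_i\le6k$.

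Step 3 yields a certificate for $c_{i+1}$. It changes each cost by at most $(n+3)\theta_i$, so $\|c_{i+1}-c\|\le\varepsilon_{i+1}$. Closed vertices keep $Y\le0$. To check the rest of $(\ast)$, take an edge $uv\notin H$. Before rounding,
$$\sigma(uv)\ge|Y(u)|+|Y(v)|+2Z(u,v).$$
If $\sigma(uv)\le\theta_i$, all these numbers become $0$, so the new cost is $0$. Otherwise the slack is unchanged, $Y(u)$ and $Y(v)$ do not decrease, and $Z(u,v)$ does not increase. Then the cost does not decrease.

**Few vertices stay free.** We claim that
$$f_{i+1}\le2\,|R_i\setminus T|.\tag{7}$$
Let $M$ be the matching after step 2. The set $M\oplus M^*$ contains vertex-disjoint augmenting paths that pair up the free vertices. Call such a path $Q$ *good* if both its ends $u,v$ lie in $T$. At most $|R_i\setminus T|$ of the paths are not good.

If $Q$ is good, then $M^*\oplus Q$ is a perfect matching of $G-u-v$. Calmness gives
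$$c(M\oplus Q)-c(M)=c(M^*)-c(M^*\oplus Q)\le\delta .$$
Hence $c_i(M\oplus Q)-c_i(M)\le\delta+(n-1)\varepsilon_i\le\theta_i$. Now apply (1), using $Y(u)=Y(v)=0$. It shows that every edge of $Q$ has slack at most $\theta_i$. It also shows that flipping $Q$ preserves the number of matched edges inside every blossom with $z_B>\theta_i$.

Flip all good paths. The resulting matching has at most $2|R_i\setminus T|$ free vertices, and its edges are tight after step 3. It has $(|B|-1)/2$ edges inside every node $B$ contracted in step 4. It therefore induces a matching of the contracted graph with at most $2|R_i\setminus T|$ free nodes. This proves (7).

Taking expectations in (7),
$$\mathbb E f_{i+1}\le2q\,2^{-i}.\tag{8}$$
In particular, the final use of (S1) takes $O(1)$ searches in expectation.

**$H$ stays small.** Condition on the state at the start of round $i$. Whether the mark of $v$ is ever examined in this round is independent of that mark. So the expectation of $\sum_{v\text{ examined}}p_v$ equals the expected number of examined marked vertices. This is at most $f_i$, since each of them ends a search.

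An opened vertex has $p_v<1$, so $\deg v=2^ip_v$. Thus round $i$ adds at most $2^i\,\mathbb Ef_i$ edges to $H$ in expectation. For $i\ge1$ this is at most $4q$, by (8). Round $0$ opens no vertex. So the final set $H$ has expected size $O(q\log n)$.

**Cost of the searches.** Let $H$ now denote the final set. We first bound the number $\beta$ of vertices that lie in blossoms.

At the start of a round, consider the nodes that are free, or contain an end of an edge of $H$, or are matched to such a node. No matched edge, blossom or edge of $H$ crosses the boundary of their union. By induction, all searches of the round stay inside this union. At most $6k+4|H|$ of these nodes are single vertices, so the round increases $\beta$ by at most that amount. Hence $\beta=O((k+|H|)\log n)$ throughout.

The standard implementation of a search [GMG86] inspects an edge only when one of its ends is outer. It then enters the edge in a priority queue according to its current slack. So edges may be supplied at the moment an outer end is opened. The event that a closed outer vertex reaches $Y=0$ is one more queue entry.

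If single vertices are initialized only when first reached, a search takes $\tilde O(1+|H|+\beta)=\tilde O(k+|H|)$ time. There are $O(k\log n)$ searches, and all other work takes $\tilde O(m\Gamma)$ time. ∎

## 5. Reducing the diameter

Suppose the vertices have positive integer *sizes* $s(v)$, with total at most $n$. The *length* of a walk $v_0,\dots,v_j$ is $\sum_{i=0}^js(v_i)$. A graph has *diameter at most $L$* if any two vertices, equal or not, are joined by a walk of length at most $L$.

Let $\lambda\ge2$ be an integer and put $L=\lceil6+4\lambda\ln n\rceil$. The next lemma is a form of ball growing [Awe85].

**Lemma 7.** If $G$ has a perfect matching, then in $\tilde O(m\Gamma)$ time we can partition $V(G)$ into a set $S$ and *clusters* such that:

- no edge joins different clusters, and each cluster has a perfect matching;
- a cluster with more than $n/2$ vertices (the *large* cluster, if there is one) induces a graph of diameter at most $L$;
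- $|S|$ is at most $2/\lambda$ times the total size of the vertices outside the large cluster.

*Proof.* Contract the edges of a perfect matching, adding sizes. In the contracted graph pick any vertex $r$. Let $d(v)$ be the least length of a walk from $r$ to $v$, possibly $\infty$. For integers $t\ge1$ define
$$I_t=\{v:d(v)<t\},\qquad S_t=\{v:d(v)-s(v)<t\le d(v)\},$$
and let $O_t$ be the set of remaining vertices. No edge joins $I_t$ to $O_t$. Each vertex $v$ lies in at most $s(v)$ of the sets $S_t$, so
$$a_t:=\sum_{j\le t}|S_j|\le s(I_t\cup S_t),\qquad b_t:=\sum_{j\ge t}|S_j|\le s(S_t\cup O_t).$$

Take the least $t$ with $|S_t|\le a_t/\lambda$. Each earlier index $j\ge2$ has $a_{j-1}<(1-1/\lambda)a_j$. Since $a_1=1$ and $a_j\le n$, we have $t\le2+\lambda\ln n$.

Suppose $I_t$ represents at most $n/2$ vertices of $G$. Make $I_t$ a cluster, add $S_t$ to $S$, and repeat on $O_t$. Charge $S_t$ to $I_t\cup S_t$.

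Otherwise take the least $t'\ge t$ with $|S_{t'}|\le b_{t'}/\lambda$. Each $j$ with $t\le j<t'$ has $b_j\ge1$ and $b_{j+1}<(1-1/\lambda)b_j$. So $t'\le t+1+\lambda\ln n$. Make $I_{t'}$ the large cluster and $O_{t'}$ another cluster, add $S_{t'}$ to $S$, and stop. Charge $S_{t'}$ to $S_{t'}\cup O_{t'}$.

Now undo the contraction. This doubles $|S|$, and the large cluster has diameter at most $2t'\le L$. The charged sets are disjoint and avoid the large cluster, which gives the bound on $|S|$. In every iteration but the last, Dijkstra's algorithm needs to scan only edges at vertices that are then removed. So the ball growing takes $\tilde O(m)$ time. ∎

## 6. The algorithm

There are three procedures. Each returns a perfect certificate for its input. Only Solve sets the parameters $n,m,\Gamma,k,\lambda,L$ and resets the sizes.

**Solve$(G_0,c_0)$.** Keep only the cheapest edge of each parallel class. Let $n$ and $m$ be the numbers of vertices and edges. If $n$ is below a suitable constant, use (S1). Otherwise set
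$$(\lambda,k)=(\lceil n^{1/8}\rceil,\lceil n^{3/4}\rceil),\quad\text{or}\quad(\lambda,k)=(\lceil n^{1/5}\rceil,\lceil n^{3/5}\rceil)\ \text{ in the bipartite case}.$$
Return Trim$(G_0,c_0)$.

We call the vertices of $G_0$ *original*. Every vertex of a later graph represents a set of original vertices, and its size is their number.

**Trim$(G,c)$.** Apply Lemma 7. Solve the large cluster, if there is one, by Phase, and the other clusters by Solve. Add the vertices of $S$ as free vertices and apply (S1).

### Predictions

The input $(G,c)$ of Phase has more than $n/2$ vertices and diameter at most $L$. Call a walk *short* if its length is at most $2L$.

If $G$ is not bipartite, every vertex $r$ has a short closed walk with an odd number of edges. To see this, fix a walk of length at most $L$ from $r$ to each vertex. Some edge joins two vertices whose walks have the same parity, and it closes the required walk.

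Give a walk $W$ with edges $e_1,\dots,e_j$ the *weight* $2^j$. Random walks below are drawn from the stated family with probability proportional to weight. Define
$$\operatorname{alt}(W)=c(e_j)-c(e_{j-1})+\dots\pm c(e_1).$$
Suppose $W$ goes from $r$ to $v$, and $|c(ab)-x(a)-x(b)|\le\tau$ on each of its edges $ab$. Then the sum telescopes:
$$\big|\operatorname{alt}(W)+(-1)^jx(r)-x(v)\big|\le j\tau.\tag{9}$$

For a vertex $r$, called a *root*, we compute a prediction $y_r$ as follows. Each median is taken over an odd number $\Theta(\log n)$ of independent samples.

- If $G$ is bipartite, put $\alpha_r=0$. Otherwise let $\alpha_r$ be the median of $\operatorname{alt}(W)/2$ over random short odd closed walks at $r$.
- For each $v$, let $y_r(v)$ be the median of $\operatorname{alt}(W)+(-1)^j\alpha_r$ over random short walks from $r$ to $v$.
- Let $\delta_r$ be the least admissible number for $c-y_r$.

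Call $\mu$ a *rough median* of a random variable $X$ if $\Pr[X\le\mu]\ge1/4$ and $\Pr[X\ge\mu]\ge1/4$. Any interval that contains $X$ with probability greater than $3/4$ contains every rough median.

**Lemma 8.** For a given root, $y_r$ and $\delta_r$ can be computed in $\tilde O(m(L+\Gamma))$ time. Each sample median is a rough median of its distribution with probability at least $1-n^{-5}$.

*Proof.* Let $C(v,\ell,p)$ be the total weight of the walks from $r$ to $v$ with length $\ell$ and edge parity $p$. The trivial walk gives $C(r,s(r),0)=1$, and the other values satisfy
$$C(v,\ell,p)=2\sum_{uv\in E}C(u,\ell-s(v),1-p).$$
We compute all values with $\ell\le2L$, and store the partial sums, in $O(mL)$ operations. A walk can then be sampled backwards in $\tilde O(L)$ time.

Only nonnegative numbers are added. So floating-point counters with $O(\log n)$ bits keep the sampling distribution within total variation distance $1/10$ of the intended one. Hoeffding's inequality gives the claim about medians.

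Admissibility is monotone in $\delta$, and it holds for $\delta=\|c-y_r\|$. The least admissible value is $0$ or one of the numbers $|(c-y_r)(e)|$. Binary search finds it with $O(\log n)$ calls to (C). ∎

### Phases

**Phase$(G,c)$.** The prediction of a root is computed when that root is first drawn in the phase, and is then kept.

1. Draw $\Theta(\log n)$ uniformly random roots. Let $\delta$ be the median of their values $\delta_r$.
2. Draw new uniformly random roots until one has $\delta_r\le\delta$. Apply Lemma 6 to $c-y_r$ and $\delta$, and add $y_r$ to $Y$. If $\delta=0$, the certificate is exact; return it.
3. Let $\varepsilon=\delta/2^j$, where $2^j$ is the least power of two that is at least $100L(n+1)^3$. Apply Lemma 5 $O(\log^2n)$ times, to obtain a perfect certificate for a cost function within $\varepsilon$ of $c$.
4. Solve $(G,c)$ by Lemma 4(a). Solve each $G_i$ with at most $n/2$ vertices by Solve. At most one $G_i$ is larger; solve it by Trim.

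By the choice of $\varepsilon$, the number $\tau$ in step 4 satisfies
$$7L\tau\le\delta/2.\tag{10}$$

By Lemmas 4–7, the output is correct for all random choices. It remains to bound the expected time.

## 7. Running time

Fix a call of Solve, and ignore for now the time spent in nested calls of Solve. Its calls of Phase form a chain. If $G$ is the graph of one phase and $G'$ is the graph of the next, then $G'$ is an induced subgraph of some $G_i$. So $G'$ is a reduction of $G$, it has a perfect matching, and (2)–(4) hold for it with some function $x$.

### Counting walks

Let $N(r,v)$ be the total weight of the short walks from $r$ to $v$ in $G$. Let $N^{\mathrm{odd}}(r)$ be the total weight of the short odd closed walks at $r$. Call a walk of $G$ *intact* if all its edges belong to $G'$, and *broken* otherwise. Call a nonempty family of walks *damaged* if broken walks carry at least a quarter of its weight.

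**Lemma 9.** Let $r,v\in V(G)$ lie in vertices $r',v'$ of $G'$, and let $N'$ denote walk weights in $G'$. Then $N'(r',v')\le N(r,v)$. If the family of short $r$–$v$ walks is damaged, then $N'(r',v')\le\frac{13}{16}N(r,v)$. The same statements hold for the short odd closed walks at $r$ and $r'$.

*Proof.* In a factor-critical graph, any two vertices $a,b$ are joined by a simple path with an even number of edges. For $a\ne b$, such a path lies in the symmetric difference of the two matchings that expose $a$ and $b$.

Take a short walk from $r'$ to $v'$ in $G'$. Replace each visit to a vertex of $G'$ by such an even path inside it, from the entry point to the exit point. Use $r$ as the first entry point and $v$ as the last exit point. The result is a walk of $G$ with the same parity and no greater length.

This map is injective, because deleting the inserted edges recovers the original walk. If the image is intact, no edge was inserted and the weight is unchanged. If the image is broken, at least two edges were inserted, so its weight is at least four times the original weight. Therefore
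$$N'(r',v')\le N_{\rm intact}(r,v)+\tfrac14N_{\rm broken}(r,v).$$
Both bounds follow. The same argument applies to odd closed walks. ∎

### The potential

For an original vertex $b$, put $w(b)=\deg_{G_0}(b)+m/n$. These numbers sum to $3m$. Extend $w$ additively to sets. Every vertex $v$ of $G$ then has $w(v)\ge\deg_G(v)$ and $w(v)\ge m/n$.

If original vertices $a,b$ lie in vertices $r,v$ of $G$ respectively, put
$$\varphi(a,b)=\ln(1+N(r,v))+\ln(1+N^{\mathrm{odd}}(r))+L+1-s(v).$$
This is at least $1$, because $s(v)\le L$. If $a$ or $b$ is no longer represented in $G$, put $\varphi(a,b)=0$. Define
$$\Phi(G)=\frac1n\sum_{a,b}w(b)\,\varphi(a,b).$$

A short walk has fewer than $2L$ edges, so $N$ and $N^{\mathrm{odd}}$ are at most $(2m)^{2L}$. Thus
$$0\le\Phi(G)=O(mL\log n).\tag{11}$$
By Lemma 9, no term $\varphi(a,b)$ increases from one phase to the next. Let $D=\Phi(G)-\Phi(G')\ge0$ be the drop in a phase, with $\Phi(G')=0$ if there is no next phase.

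For the analysis, imagine that the predictions of all roots are drawn at the start of the phase. Call the phase *regular* if all their sample medians are rough medians, and $\delta$ is a rough median of $\delta_r$ for a uniformly random root $r$. By Lemma 8, Hoeffding's inequality and a union bound, a phase is regular with probability at least $1-n^{-2}$. Put
$$\bar q=\frac1{|V(G)|}\sum_{r\in V(G)}q(c-y_r,\delta).$$
Regularity and $\bar q$ are both determined by the end of step 1.

**Lemma 10.** In a regular phase, whatever the later random choices are, $D=\Omega(\bar q)$ and $D=\Omega(km/n)$.

*Proof.* Write $V=V(G)$. Suppose first that there is no next phase. Then $D=\Phi(G)\ge\frac1n|V|^2\frac mn\ge m/4$. This suffices, since $\bar q\le2m$ and $k\le n$.

Now suppose there is a next phase, so that $\delta>0$. For each root $r$, define a set $T_r\subseteq V$ as follows.

- Put $T_r=\emptyset$ if $r$ lies in no vertex of $G'$, or if the family of short odd closed walks at $r$ is damaged.
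- Otherwise let $T_r$ consist of those $v$ for which $\{v\}$ is a vertex of $G'$ and the family of short $r$–$v$ walks is not damaged.

*Step 1: vertices outside $T_r$ lower the potential.* Let $v\notin T_r$, and let $a$ and $b$ be original vertices in $r$ and $v$. At least one of the following happens:

- $\varphi(a,b)$ becomes $0$;
- the size of the vertex containing $b$ increases;
- one of the two walk weights in $\varphi(a,b)$ is at least $1$ and falls to at most $13/16$ of its value.

In each case $\varphi(a,b)$ falls by at least $\kappa=\ln(32/29)$. Hence
$$D\ge\frac\kappa n\sum_{r\in V}w(V\setminus T_r).\tag{12}$$

*Step 2: the prediction is accurate on $T_r$.* Fix $r$ with $T_r\ne\emptyset$. We first arrange that $|\alpha_r-x(r)|\le L\tau$.

If $G$ is bipartite, add a constant to $x$ on one side and subtract it on the other, so that $x(r)=0=\alpha_r$. This preserves (2)–(4). Indeed, if $u,v$ are on the same side, then there is no edge $uv$, and $G-u-v$ has no perfect matching.

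If $G$ is not bipartite, then (2), (3) and (9) give $|\operatorname{alt}(W)/2-x(r)|\le L\tau$ for every intact short odd closed walk $W$ at $r$. These walks carry more than $3/4$ of the weight. So the rough median $\alpha_r$ satisfies the same bound.

Now let $v\in T_r$. By (9), every intact short $r$–$v$ walk gives a value within $2L\tau+L\tau$ of $x(v)$. Again these walks carry more than $3/4$ of the weight. So
$$|y_r(v)-x(v)|\le3L\tau\qquad(v\in T_r).$$

Put $\bar c=c-y_r$. Combining the last bound with (2)–(4) and (10), we obtain the following for distinct $u,v\in T_r$:

- (i) every edge $uv$ of $G$ has $\bar c\ge-\delta/2$;
- (ii) every edge $uv$ of $G'$ has $\bar c\le\delta/2$;
- (iii) $\operatorname{opt}(G-u-v,\bar c)\ge\operatorname{opt}(G,\bar c)-\delta/2$.

These statements hold vacuously when $T_r=\emptyset$.

*Step 3: the first bound.* By (i) and (iii), $T_r$ is $\delta$-calm for $c-y_r$. So $q(c-y_r,\delta)\le w(V\setminus T_r)$. Since $|V|>n/2$, (12) gives $D\ge\kappa\bar q/2$.

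*Step 4: the second bound.* Suppose $|V\setminus T_r|\le k$. We show that $\delta/2$ is admissible for $c-y_r$.

By (i), every edge with $\bar c<-\delta/2$ has an end in $V\setminus T_r$. This gives condition 1.

For condition 2, take a perfect matching of $G'$ and keep the edges with both ends in $T_r$. By (ii), they have $\bar c\le\delta/2$. At most $k$ vertices of $G'$ lie outside $T_r$, so the kept edges miss at most $k$ vertices of $T_r$. They therefore miss at most $2k$ vertices of $G$.

Thus $\delta_r\le\delta/2<\delta$. By regularity, at least $|V|/4>n/8$ roots have $\delta_r\ge\delta$. Each of them must have $|V\setminus T_r|>k$, and hence $w(V\setminus T_r)>km/n$. Now (12) gives $D\ge\kappa km/(8n)$. ∎

### Proof of Theorem 1

Charge to each phase its own work and the application of Lemma 7 that follows it. The searches in Trim are counted separately.

In a regular phase, at least a quarter of the roots have $\delta_r\le\delta$. So step 2 draws at most four roots in expectation, and the chosen root satisfies $\mathbb E\,q(c-y_r,\delta)\le4\bar q$. By Lemmas 4–8, the expected charge, conditioned on the predictions and on $\delta$, is
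$$\tilde O\big(m(\Gamma+L)+k^2+k\bar q\big).$$

In an irregular phase, at least one root has $\delta_r\le\delta$, so step 2 draws at most $n$ roots in expectation. Also $q\le2m$ always holds. A phase is irregular with probability at most $n^{-2}$, so this case adds only $\tilde O(m)$ to the expected charge.

By Lemma 10 and $m/n\ge1/2$, the expected charge of a phase, conditioned on its input, is therefore at most
$$\tilde O\Big(k+\frac{n(\Gamma+L)}k\Big)\cdot\mathbb E D .$$
The drops $D$ are nonnegative, and by (11) they sum to $\tilde O(mL)$ over all phases.

Next consider the searches in Trim. Lemma 7 charges each set $S$ to original vertices that never return to the chain of phases. So the sets $S$ contain at most $2n/\lambda$ vertices in total, and these searches take $\tilde O(mn/\lambda)$ time.

Since $L=\tilde O(\lambda)$, the expected time of a call of Solve, excluding nested calls of Solve, is
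$$\tilde O\Big(\frac{mn}\lambda+m\lambda\Big(k+\frac{n(\Gamma+\lambda)}k\Big)\Big).$$

- For $\Gamma=n^{1/2}$, $\lambda\approx n^{1/8}$ and $k\approx n^{3/4}$, this is $\tilde O(mn^{7/8})$.
- For $\Gamma\approx\lambda\approx n^{1/5}$ and $k\approx n^{3/5}$, this is $\tilde O(mn^{4/5})$. If the input is bipartite, all graphs passed to Solve, (C) and (I) are subgraphs of it, so this value of $\Gamma$ applies.

Finally, the directly nested calls of Solve receive edge-disjoint graphs with at most $n/2$ vertices each. So the calls at depth $j$ have at most $m$ edges in total and at most $n/2^j$ vertices each. Summing over $j$ gives a geometric series, and the theorem follows. ∎
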